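\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\GEN}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}

\title[Isomorphic modular group algebras]{On isomorphic modular group algebras in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{group algebras, isomorphism problem, blocks, fusion systems.}
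\subjclass[2020]{20C05, 20C20, 16S34}

\begin{document}

\begin{abstract}
For every odd prime $p$ we construct non-isomorphic finite groups, each with a self-centralizing normal Sylow $p$-subgroup, whose group algebras are isomorphic over $\F_{p^2}$ but not over $\F_p$. These algebras are blocks with different fusion systems, and the corresponding blocks in characteristic zero are not even stably equivalent of Morita type. This answers, in every odd characteristic, a question of Linckelmann on lifting isomorphisms of blocks.
\end{abstract}

\maketitle

This paper is concerned with how much of a finite group $G$ can be recovered from its group algebra $kG$ over a field $k$ of characteristic $p>0$.
Normal subgroups of order prime to $p$ cause many accidental isomorphisms. For instance, the two non-abelian groups of order $8$ have the same group algebra over every field of odd characteristic.
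It is therefore natural to assume that $G$ has a normal $p$-subgroup containing its own centralizer, in which case $kG$ is a single block.
Over the $p$-adic integers such groups are very rigid. A $p$-group is determined by its group ring \cite{RS87,Wei88}, and the $F^*$-theorem extends much of this rigidity to the larger class (see \cite{Her16}).

Over $k$, the case of $p$-groups is the modular isomorphism problem \cite{Mar22}.
It is one of the motivations for the study of tensor factorizations of $kG$. That study was started by Carlson and Kov\'acs \cite{CK95} and continued over the prime field by Garc\'ia-Lucas, del R\'io and Sakurai \cite{GLdRS26}. Sakurai \cite{Sak26} has since proved unique factorization for split local algebras.
The isomorphism problem itself has a negative answer in characteristic $2$.

\begin{theorem}\cite{GLMdR22}\label{GLMdR}
There are non-isomorphic finite $2$-groups whose group algebras are isomorphic over every field of characteristic $2$.
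\end{theorem}

For odd $p$ the problem is open (see \cite{Tuz26} for recent progress). It is also unknown whether, for two given $p$-groups, the existence of an isomorphism can depend on the field \cite{GLdR24,MS26}.
We show that as soon as a quaternion group is placed on top of a $p$-group, counterexamples exist for every odd prime, and they do depend on the field.

\begin{theorem}\label{main}
Let $p$ be an odd prime. There are a group $P$ of order $p^{17}$ and class $2$, and two faithful actions of $Q_8$ on $P$, whose semidirect products $G$ and $H$ have the following properties.
\begin{enumerate}
\item\label{main1} Let $k$ be a field of characteristic $p$. If $k$ contains $\F_{p^2}$, then $kG\cong kH$. Otherwise $kG$ and $kH$ are not Morita equivalent.
\item\label{main2} Let $\OO$ be a complete discrete valuation ring of characteristic $0$ and residue characteristic $p$. Then there is no stable equivalence of Morita type between $\OO G$ and $\OO H$.
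\item\label{main3} The fusion systems of $G$ and $H$ at $p$ are not isomorphic.
\end{enumerate}
\end{theorem}

In block theory one wants to know which properties of a block over $\OO$ are already determined by its reduction to the residue field $k$ (see \cite{NS18}). The most optimistic possibility is the following.

\begin{question}\cite[Question 4.9]{Lin18}\label{LinQuestion}
If two blocks of finite groups become isomorphic over $k$, must they be isomorphic over $\OO$?
\end{question}

As explained in \cite[Section 2.2]{Mar22}, Theorem~\ref{GLMdR} gives a negative answer for $p=2$.
For odd $p$ we know of no earlier counterexample, nor of an earlier pair of blocks that are Morita equivalent over an algebraically closed field and have different fusion systems.
Theorem~\ref{main} provides both, and the construction gives arbitrarily many blocks with the same reduction.

\begin{corollary}\label{corollary}
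Let $\OO$ be a complete discrete valuation ring of characteristic $0$ whose residue field $k$ is algebraically closed of odd characteristic $p$. For every $n\ge1$ there are directly indecomposable finite groups $G_0,\dots,G_n$ such that:
\begin{enumerate}
\item the algebras $kG_j$ are blocks, and they are all isomorphic;
\item the fusion systems of these blocks are pairwise non-isomorphic;
\item no two of the blocks $\OO G_j$ are Morita equivalent, derived equivalent or stably equivalent of Morita type.
\end{enumerate}
\end{corollary}

The Sylow $p$-subgroups in our examples are isomorphic. So we do not settle the modular isomorphism problem for groups of odd prime power order, nor the question whether a block in odd characteristic determines its defect group.

The reason behind Theorem~\ref{main} is simple. The automorphisms of $P$ realize the symplectic group of $P/\Phi(P)$ over $\F_p$, whereas those of $kP$ realize it over $k$. The two actions of $Q_8$ correspond to two quadratic forms, which are different over $\F_p$ and isometric over $\F_{p^2}$.

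\bigskip
We first fix some notation. From now on $p$ is an odd prime and $k$ is a field of characteristic $p$. Isomorphisms and equivalences of algebras are linear over the coefficient ring.
For an $\F_p$-space $X$ we put $X_k=k\otimes_{\F_p}X$.
If $P$ is a finite $p$-group, $I(P)$ denotes the augmentation ideal of $kP$, and we identify $I(P)/I(P)^2$ with $(P/\Phi(P))_k$.
The \emph{linear part} of an isomorphism between two such group algebras is the map it induces on these quotients.

Choose $r,s\in\Z_p$ with $r^2+s^2=-1$, and let
$$E=\left\langle\begin{pmatrix}0&-1\\1&0\end{pmatrix},\begin{pmatrix}r&s\\s&-r\end{pmatrix}\right\rangle\le\SL_2(\Z_p).$$
Then $E\cong Q_8$ and $\Z_pE\cong\Z_p^4\times M_2(\Z_p)$. The natural module $W=\F_p^2$ is absolutely simple, and $E$ preserves the alternating form $\det$ on it.

By a \emph{quadratic space} we mean a space $U=\F_p^m$, with $m\ge1$, together with a non-degenerate symmetric bilinear form $b$.
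Given $U$ and an integer $a\ge2$, put
$$L=(\Z/p^a)^2\otimes(\Z/p^a)^m\quad\text{and}\quad V=L/pL=W\otimes U.$$
The formula
$$\omega(w\otimes u,w'\otimes u')=\det(w,w')\,b(u,u')$$
defines a non-degenerate alternating form on $V$, which we also regard as an $\F_p$-valued form on $L$.
Let $P(U,a)$ be the set $L\times\F_p$ with the product
$$(v,t)(v',t')=\bigl(v+v',\ t+t'+\tfrac12\omega(v,v')\bigr).$$
This is a $p$-group of class $2$. Its derived subgroup is generated by $z=(0,1)$. Its center and its Frattini subgroup are both $pL\times\F_p$, and its Frattini quotient is $V$.

A symplectic basis of $V$ lifts to a basis of $L$, and so gives elements $x_1,y_1,\dots,x_m,y_m$ of $P(U,a)$. Together with $z$ they generate the group, with defining relations
\begin{equation}\label{presentation}
z^p=x_i^{p^a}=y_i^{p^a}=1,\qquad x_iy_i=zy_ix_i,\qquad\text{all other pairs of generators commute.}
\end{equation}
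In particular, up to isomorphism $P(U,a)$ depends only on $m$ and $a$.

Every automorphism $g$ of $L$ preserving $\omega$ acts on $P(U,a)$ by $(v,t)\mapsto(gv,t)$. This applies to the elements of $E$, acting on the first tensor factor of $L$.
For quadratic spaces $U_1,\dots,U_n$ we define
$$G(U_1,\dots,U_n)=\bigl(P(U_1,2)\times P(U_2,3)\times\dots\times P(U_n,n+1)\bigr)\rtimes E,$$
where $E$ acts diagonally.
The element $-1\in E$ inverts the abelianization of the Sylow $p$-subgroup $P$ of this group, and it lies in every non-trivial subgroup of $E$. Hence $E$ embeds in $\Out(P)$ and $P$ contains its centralizer. The group algebra is therefore a single block, with defect group $P$.

The substitution used in our first lemma is a familiar automorphism of quantum tori. The point is that it respects the power relations in \eqref{presentation} when $a\ge2$.

\begin{lemma}\label{symplectic}
Let $P=P(U,a)$. Every element of $\Sp(V_k)$ is the linear part of an automorphism of $kP$.
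\end{lemma}

\begin{proof}
For $y\in V$ and $\tau\in k$ consider the transvection $T_{y,\tau}(v)=v+\tau\omega(v,y)y$ of $V_k$. We first realize these maps.
Let $y\ne0$, and choose the generators in \eqref{presentation} so that $y_1$ maps to $y$. Put
$$f=1+\tau(y_1-1).$$
We claim that \eqref{presentation} still holds when $x_1$ is replaced by the unit $x_1f$.
Since $f$ commutes with all the generators other than $x_1$, only the order of $x_1f$ needs attention.
We have $(x_1f)^p=x_1^pF$, where $F$ is the product of the $p$ elements $x_1^{-i}fx_1^i$, $0\le i<p$, of the commutative algebra $k\GEN{y_1,z}$.
The elements $x_1^p$ and $f^p=1+\tau^p(y_1^p-1)$ are central in $kP$. Hence $F^p=f^{p^2}$ and, as $a\ge2$,
$$(x_1f)^{p^a}=F^{p^{a-1}}=f^{p^a}=1+\tau^{p^a}(y_1^{p^a}-1)=1.$$
Thus there is an endomorphism of $kP$ that sends $x_1$ to $x_1f$ and fixes the other generators. Its linear part is $T_{y,\tau}$, which is invertible, so it is an automorphism.

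If $y,y'\in V$ are orthogonal, then $T_{y+y',\tau}T_{y,-\tau}T_{y',-\tau}$ is the map
$$v\mapsto v+\tau\bigl(\omega(v,y)y'+\omega(v,y')y\bigr).$$
Let $y$ and $y'$ run through a fixed symplectic basis of $V$. Then these maps and the $T_{y,\tau}$ give all the root subgroups of $\Sp(V_k)$, and the root subgroups generate $\Sp(V_k)$.
\end{proof}

\begin{proposition}\label{equivariant}
Let $U$ and $\tilde U$ be quadratic spaces and let $g\colon U_k\to\tilde U_k$ be an isometry. For every $a\ge2$ there is an $E$-equivariant algebra isomorphism $kP(U,a)\to kP(\tilde U,a)$ with linear part $1\otimes g$.
\end{proposition}

\begin{proof}
Write $P=P(U,a)$ and $\tilde P=P(\tilde U,a)$. By \eqref{presentation} there is a group isomorphism $P\to\tilde P$ which induces an isometry of the Frattini quotients. The map $1\otimes g$ is also an isometry. So Lemma~\ref{symplectic} yields an algebra isomorphism $\psi\colon kP\to k\tilde P$ with linear part $1\otimes g$.

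Let $N_i$ be the group of automorphisms of $kP$ that act trivially on $I(P)/I(P)^{i+1}$. The $N_i$ are normal in $\Aut(kP)$, and $N_i=1$ for large $i$. The map $\nu\mapsto\nu-1$ embeds $N_i/N_{i+1}$ in the additive group
$$\Hom_k\bigl(I(P)/I(P)^2,\ I(P)^{i+1}/I(P)^{i+2}\bigr).$$
Hence these quotients are elementary abelian $p$-groups. As $|E|$ is prime to $p$, induction along the series shows that $H^1(E,N_1)$ is trivial.

Since $1\otimes g$ commutes with the action of $E$, the map $h\mapsto\psi^{-1}h\psi h^{-1}$ is a cocycle $E\to N_1$. So it has the form $h\mapsto\nu h\nu^{-1}h^{-1}$ for some $\nu\in N_1$. Then $\psi\nu$ is $E$-equivariant and has linear part $1\otimes g$.
\end{proof}

Next we show that the group algebra remembers enough of the form to make the field matter.

\begin{lemma}\label{witt}
If $kG(U)$ and $kG(\tilde U)$ are Morita equivalent, then $U_k$ and $\tilde U_k$ have the same Witt index.
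\end{lemma}

\begin{proof}
Write $P=P(U,2)$, $I=I(P)$ and $A=kG(U)$. The radical $J$ of $A$ satisfies $J^i/J^{i+1}=I^i/I^{i+1}\otimes kE$.
Let $R$ be the space of antisymmetric tensors in $V_k\otimes V_k$ that are annihilated by $\omega$.
For $v,v'\in V_k=I/I^2$ we have $vv'-v'v=\omega(v,v')(z-1)$ in $I^2/I^3$. Hence $R$ lies in the kernel of the multiplication map $V_k\otimes V_k\to I^2/I^3$.
As $p$ is odd, the second and third dimension subgroups of $P$ are $pL\times\F_p$ and $pL\times0$. By Jennings' theorem \cite{Jen41}, $\dim I^2/I^3=\dim S^2(V_k)+1$. Comparing dimensions, we obtain
\begin{equation}\label{quadratic}
I^2/I^3=(V_k\otimes V_k)/R.
\end{equation}

Let $f$ be a primitive idempotent in the component $M_2(k)$ of $kE$, and let $e\in kE$ be the idempotent of one of the four linear characters $\chi$ of $E$. These five idempotents represent the simple $A$-modules.
We have $(J/J^2)e=V_ke$ and $e(J/J^2)=eV_k$, with $h\in E$ acting by
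$$h\cdot ve=\chi(h)\,h(v)e\quad\text{and}\quad ev\cdot h=\chi(h)\,e\,h^{-1}(v).$$
These actions involve only the factor $W_k$ of $V_k=W_k\otimes U_k$, and they make $W_k$ a simple left and a simple right $kE$-module.
So, in the quiver of $A$, the vertex $f$ is adjacent to the four other vertices, and each of those is adjacent only to $f$. Moreover,
$$e(J/J^2)f=e(w\otimes U_k)\quad\text{and}\quad f(J/J^2)e=(w'\otimes U_k)e$$
for some non-zero $w,w'\in W_k$. The pairing $\det$ between the right and the left module $W_k$ is non-degenerate and $kE$-balanced, so $\det(w,w')\ne0$.

For $x\in kP$ we have $exe=\bar xe$, where $\bar x$ is the average of the $E$-conjugates of $x$.
The $E$-fixed tensors in $W_k\otimes W_k$ form a line, spanned by the antisymmetric tensor $\iota$ on which $\det$ takes the value $1$. Hence the average of $w\otimes w'$ is $\det(w,w')\iota$.
Therefore, for $u,u'\in U_k$, the product of $e(w\otimes u)$ and $(w'\otimes u')e$ in $J^2/J^3$ is a non-zero multiple of
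$$\bigl(\iota\otimes(u\otimes u')+R\bigr)e.$$
By \eqref{quadratic}, this product vanishes if and only if $u\otimes u'=u'\otimes u$ and $b(u,u')=0$.
Consequently, the elements of $e(J/J^2)f$ that annihilate some non-zero element of $f(J/J^2)e$ correspond exactly to the vectors $u$ with $b(u,u)=0$. The largest dimension of a subspace consisting of such elements is the Witt index of $U_k$, whichever $\chi$ is chosen.

This number is defined in terms of the basic algebra of $A$, and the vertex $f$ is singled out by the quiver. The lemma follows.
\end{proof}

We turn to characteristic zero. Until the proof of Theorem~\ref{main}, $\OO$ is a complete discrete valuation ring of characteristic $0$ with algebraically closed residue field $k$. The group $G=P\rtimes E$ is one of the groups $G(U_1,\dots,U_n)$.

We use Weiss' criterion \cite{Wei88}, in the generality of \cite[Theorem 1.2]{MSZ20}. It concerns a finite $p$-group $\Gamma$, a normal subgroup $N$ and an $\OO\Gamma$-lattice $M$. If $M$ is free over $\OO N$ and $M^N$ is a permutation $\OO(\Gamma/N)$-module, then $M$ is a permutation $\OO\Gamma$-module.
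The next lemma is in the spirit of the $F^*$-theorem, and applying the criterion to a bimodule in this way is standard (compare \cite{BKL20}). We include a proof for our groups.

\begin{lemma}\label{rigid}
Let $\theta$ be an automorphism of $\OO G$ that fixes the isomorphism class of the trivial $kG$-module. Then $\theta$ is the product of an inner automorphism and an automorphism of $G$.
\end{lemma}

\begin{proof}
First observe that $P$ acts trivially in every representation of $G$ of degree at most $2$ in characteristic $0$. Indeed, the non-linear irreducible characters of $P$ have degree at least $3$, and each non-trivial linear character of $P$ has $8$ conjugates under $E$.

Let $M$ be the $\OO(G\times G)$-lattice $\OO G$ with the action $(g,h)x=gx\theta(h)^{-1}$. It is indecomposable, as $\OO G$ is a block. It is free over $N=P\times1$ and over $1\times P$.
As a right $\OO G$-module, $M^N$ is isomorphic to $\OO E$, which is a direct sum of lattices of rank at most $2$. By the first paragraph, $1\times P$ acts trivially on $M^N$.
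Weiss' criterion now gives a basis of $M$ which is permuted by $P\times P$.

Both $N$ and $1\times P$ act freely on this basis, and $1\times P$ preserves each $N$-orbit. Thus there are exactly $8$ orbits, and the stabilizers have the form
$$\Delta_\gamma=\{(\gamma(x),x):x\in P\},\qquad\gamma\in\Aut(P).$$
Let $\Sigma\subseteq\Out(P)$ be the set of classes of the automorphisms $\gamma$ that occur, so that $1\le|\Sigma|\le8$.
Transitive permutation modules of a $p$-group are indecomposable and determine their stabilizers up to conjugacy. So, by the Krull--Schmidt theorem, $\Sigma$ depends only on the restriction of $M$ to $P\times P$.
This restriction is stable under conjugation by $E\times E$, whence $E\Sigma E=\Sigma$. Since $|E|=8$, it follows that $\Sigma=E\gamma=\gamma E$ in $\Out(P)$ for some $\gamma\in\Aut(P)$.

By the Schur--Zassenhaus theorem we can change $\gamma$ by an inner automorphism so that it normalizes $E$ in $\Aut(P)$. Then $\gamma$ extends to an automorphism of $G$. Replacing $\theta$ by $\theta\gamma^{-1}$, we may assume that $\Sigma=E$.
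All the stabilizers are now conjugate in $G\times G$ to the diagonal subgroup $\Delta P$.

The index of $P\times P$ in $G\times G$ is prime to $p$, so $M$ is a direct summand of
$$\Ind_{\Delta P}^{G\times G}\OO=\Ind_{\Delta G}^{G\times G}\OO E.$$
Hence $M$ is a direct summand of $\Ind_{\Delta G}^{G\times G}S$ for some indecomposable summand $S$ of $\OO E$.
Reduce to $k$ and take coinvariants under $G\times1$. The induced module gives the simple module $k\otimes_\OO S$, while $M$ gives the trivial module, by hypothesis.
Therefore $S$ is trivial and $M\cong\Ind_{\Delta G}^{G\times G}\OO=\OO G$. This means that $\theta$ is inner.
\end{proof}

For a finite-dimensional $k$-algebra $A$, let $\Out^\circ(A)$ be the identity component of the algebraic group $\Out(A)$. Its elements fix the isomorphism class of every simple module.
Let $\Lambda(G)$ be the subgroup of $\Out^\circ(kG)$ formed by the classes of reductions of automorphisms of $\OO G$.
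By Lemma~\ref{rigid}, $\Lambda(G)$ is contained in the image of $\Aut(G)$. In particular it is finite.

We need the following theorem of Rouquier \cite[Th\'eor\`eme 4.15]{Rou11}. Suppose that an $A$-$B$-bimodule $X$ induces a stable equivalence of Morita type between self-injective $k$-algebras $A$ and $B$. Then there is an isomorphism $\sigma\colon\Out^\circ(A)\to\Out^\circ(B)$ such that, for every $\alpha\in\Out^\circ(A)$, the bimodules $A_\alpha\otimes_AX$ and $X\otimes_BB_{\sigma(\alpha)}$ are isomorphic up to projective summands. Here $A_\alpha$ is the bimodule $A$ with the right action twisted by $\alpha$.

\begin{lemma}\label{stable}
Let $G$ and $H$ be two groups of the form $G(U_1,\dots,U_n)$. If $\OO G$ and $\OO H$ are stably equivalent of Morita type, then $|\Lambda(G)|=|\Lambda(H)|$.
\end{lemma}

\begin{proof}
Let the $\OO G$-$\OO H$-bimodule $X$ and the $\OO H$-$\OO G$-bimodule $Y$ induce mutually inverse stable equivalences. Let $\sigma\colon\Out^\circ(kG)\to\Out^\circ(kH)$ be the isomorphism given by the reduction of $X$.
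Take an automorphism $\theta$ of $\OO G$ representing a class $\alpha\in\Lambda(G)$, and write
$$Y\otimes_{\OO G}(\OO G)_\theta\otimes_{\OO G}X=M\oplus Q,$$
where $Q$ is a projective bimodule and $M$ has no non-zero projective summand.
Projective summands of the reduction of a lattice over a group ring lift to summands of the lattice. So $k\otimes_\OO M$ has no non-zero projective summand either, and Rouquier's theorem gives $k\otimes_\OO M\cong(kH)_{\sigma(\alpha)}$.

It follows that $M$ is free of rank $1$ as a left $\OO H$-module. The right action on a generator defines an endomorphism of $\OO H$ whose reduction represents $\sigma(\alpha)$, and this is an automorphism by Nakayama's lemma.
Thus $\sigma$ embeds $\Lambda(G)$ in $\Lambda(H)$. Interchanging $G$ and $H$ completes the proof.
\end{proof}

For a prime $\ell$, we write $d_\ell$ for the $\ell$-part of a positive integer $d$.

\begin{proposition}\label{order}
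Let $G=G(U_1,\dots,U_n)$, and let $\ell$ be a prime not dividing $6p(p-1)$. Then
$$|\Lambda(G)|_\ell=\prod_{i=1}^n|\Or(U_i)|_\ell.$$
\end{proposition}

\begin{proof}
Put $P_i=P(U_i,i+1)$ and $V_i=W\otimes U_i$, so that $P=P_1\times\dots\times P_n$.

We begin with the upper bound. Let $S$ be a Sylow $\ell$-subgroup of $\Aut(G)$. The number of Sylow $2$-subgroups of $G$ is a power of $p$, so after a conjugation we may assume that $S$ normalizes $E$. Since $|\Aut(Q_8)|=24$, it centralizes $E$. Hence $S$ acts faithfully on $P$, and therefore on $P/\Phi(P)$.

The subgroup $K_i=P_1\cdots P_i\Phi(P)$ is characteristic in $P$, because it is generated by $\Phi(P)$ and the elements whose order modulo $P'$ divides $p^{i+1}$. Put $K_0=\Phi(P)$. As $\ell\ne p$, the group $S$ acts faithfully on the sum of the quotients $K_i/K_{i-1}\cong V_i$.
Commutation induces on $V_i$ the form $\omega$, with values in the group $K_i'/K_{i-1}'$ of order $p$. The action of $S$ on this last group is trivial, since $\ell\nmid p-1$.
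Thus the elements of $S$ preserve $\omega$ and commute with $E$. As $W$ is absolutely simple, they act on $V_i$ as $1\otimes g$ with $g\in\Or(U_i)$.
So $S$ embeds in $\prod_i\Or(U_i)$. The upper bound follows, because $\Lambda(G)$ lies in the image of $\Aut(G)$.

For the lower bound, let $T_i$ be a Sylow $\ell$-subgroup of $\Or(U_i)$. It is contained in $\SO(U_i)$. By the Schur--Zassenhaus theorem it lifts to a group of matrices over $\Z/p^{i+1}$. In this way $T_i$ acts on $P_i$, commuting with $E$, and $T=T_1\times\dots\times T_n$ becomes a subgroup of $\Aut(G)$. It suffices to show that $T$ maps injectively into $\Out^\circ(kG)$.

Let $C_i$ be the algebraic group of $E$-equivariant automorphisms of $kP_i$, and let $\pi\colon C_i\to\GL((V_i)_k)$ be the linear part.
By Proposition~\ref{equivariant}, $\pi(C_i)$ contains the connected group $1\otimes\SO((U_i)_k)$. Hence so does $\pi(C_i^\circ)$, and $T_i\le C_i^\circ\ker\pi$.
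The proof of that proposition shows that the exponent of $\ker\pi$ is a power of $p$. Therefore $T_i\le C_i^\circ$.
The connected group $\prod_iC_i^\circ$ acts algebraically on
$$kG=(kP_1\otimes\dots\otimes kP_n)\rtimes E,$$
so $T$ maps into $\Out^\circ(kG)$.

Finally, suppose that $t=(t_1,\dots,t_n)\in T$ acts on $kG$ as conjugation by a unit $x$. As $t$ fixes $kE$ pointwise, $x$ is congruent to a central element of $kE$ modulo the radical $J$ of $kG$.
Let $e\in kE$ be the idempotent of the trivial character. The left $kE$-module $(J/J^2)e\cong\bigoplus_i(V_i)_k$ is a sum of copies of $W_k$, so conjugation by $x$ acts on it as a scalar.
Hence each $t_i$ is a scalar isometry of odd order, and $t=1$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c$ be a non-square in $\F_p$. Let $U^+$ and $U^-$ be the quadratic spaces of dimension $4$ with diagonal Gram matrices $(1,-1,1,-1)$ and $(1,-1,1,-c)$, respectively. Put $G=G(U^+)$ and $H=G(U^-)$. By \eqref{presentation}, their Sylow $p$-subgroups are isomorphic and have order $p^{17}$.

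\eqref{main1} The field $k$ contains $\F_{p^2}$ if and only if $c$ is a square in $k$.
In that case $U^+_k$ and $U^-_k$ are isometric. The equivariant isomorphism of Proposition~\ref{equivariant}, together with the identity of $E$, then gives $kG\cong kH$.
Otherwise $U^+_k$ and $U^-_k$ have Witt indices $2$ and $1$, and Lemma~\ref{witt} applies.

\eqref{main2} Stable equivalences of Morita type survive extension of scalars, so we may assume that the residue field of $\OO$ is algebraically closed.
Since $p^2+1\equiv2\pmod4$, there is an odd prime $\ell$ dividing $p^2+1$. As $-1$ is not a square modulo $3$, this prime does not divide $6p(p^2-1)$.
The orthogonal groups of our two spaces have orders
\begin{equation}\label{orders}
|\Or(U^+)|=2p^2(p^2-1)^2\quad\text{and}\quad|\Or(U^-)|=2p^2(p^2-1)(p^2+1).
\end{equation}
By Proposition~\ref{order}, $\ell$ divides $|\Lambda(H)|$ but not $|\Lambda(G)|$. The claim follows from Lemma~\ref{stable}.

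\eqref{main3} An isomorphism of the fusion systems is an isomorphism $\gamma\colon P\to\tilde P$ of the Sylow $p$-subgroups which, in particular, carries $\Inn(P)E$ to $\Inn(\tilde P)E$.
By the Schur--Zassenhaus theorem we may assume that $\gamma$ carries $E$ to $E$. It then extends to an isomorphism $G\to H$, contrary to \eqref{main2}.
\end{proof}

\begin{remark}{\rm
Dimension $4$ was chosen so that a suitable prime $\ell$ exists for every $p$. The planes with diagonal Gram matrices $(1,-1)$ and $(1,-c)$ give groups of order $8p^9$, for which the proof of \eqref{main1} is unchanged. These groups are then non-isomorphic, so \eqref{main3} holds for them as well.}
\end{remark}

\begin{proof}[Proof of Corollary~\ref{corollary}]
Let $G_j=G(U_1,\dots,U_n)$, where $U_i=U^-$ for $i\le j$ and $U_i=U^+$ for $i>j$.
We have already seen that $kG_j$ is a block. The tensor product of the equivariant isomorphisms of Proposition~\ref{equivariant} shows that $kG_j\cong kG_0$.

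With $\ell$ as above, Proposition~\ref{order} and \eqref{orders} give $|\Lambda(G_j)|_\ell=\bigl((p^2+1)_\ell\bigr)^j$.
By Lemma~\ref{stable}, no two of the blocks $\OO G_j$ are stably equivalent of Morita type. A Morita or derived equivalence between such blocks would induce a stable equivalence of Morita type \cite{Ric91}, so these are excluded too.
In particular the groups $G_j$ are pairwise non-isomorphic. By the argument for Theorem~\ref{main}\eqref{main3}, so are their fusion systems.

It remains to see that $G_j=P\rtimes E$ is directly indecomposable. Since $Q_8$ is indecomposable, in any decomposition into two direct factors one factor $D$ has odd order. Then $D$ is a direct factor of $P$ and is centralized by $E$. But $C_P(E)=P'\le\Phi(P)$, so $D=1$.
\end{proof}

Our isomorphisms need a quadratic extension of the prime field, and our defect groups are non-abelian. This suggests two further problems.

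\begin{question}
Let $p$ be odd.
\begin{enumerate}
\item Are there non-isomorphic finite groups $G$ and $H$, each with a self-centralizing normal Sylow $p$-subgroup, such that $\F_pG\cong\F_pH$?
\item Does Question~\ref{LinQuestion} have a positive answer for blocks with abelian defect groups?
\end{enumerate}
\end{question}

A counterexample to the modular isomorphism problem for odd $p$ would answer the first one. Our method does not produce such a counterexample: the vanishing of $H^1(E,N_1)$ in Proposition~\ref{equivariant} is what turns an isometry into an equivariant isomorphism, and it relies on the order of $E$ being prime to $p$.

\end{document}
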